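\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\eps{\epsilon}
\def\dist{\operatorname{dist}}
\def\cA{\mathcal A}\def\cB{\mathcal B}\def\cC{\mathcal C}\def\cD{\mathcal D}
\def\cE{\mathcal E}\def\cF{\mathcal F}\def\cG{\mathcal G}\def\cJ{\mathcal J}
\def\cK{\mathcal K}\def\cL{\mathcal L}\def\cM{\mathcal M}\def\cN{\mathcal N}
\def\cS{\mathcal S}\def\cT{\mathcal T}\def\cV{\mathcal V}\def\cX{\mathcal X}

\title{\bfseries Segregated solutions for nonlinear Schr\"odinger systems with sublinear coupling and non-symmetric potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent\textbf{Abstract:} We study the system
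\[
-\Delta u+K_1(x)u=\mu u^{p-1}+\beta\partial_1G(u,v),\qquad
-\Delta v+K_2(x)v=\nu v^{p-1}+\beta\partial_2G(u,v)
\]
in $\R^N$, where $N\ge2$, $2<p<2^*$ and the coupling may be sublinear. For $\beta<0$ and radial potentials, Guo and Zhang found infinitely many nonnegative segregated solutions. We obtain such solutions in every dimension with no symmetry and no smallness assumption, for potentials that decrease regularly to their limit. An example is $K_i=1+a_i(x/|x|)|x|^{-m_i}+O(|x|^{-m_i-\theta})$ with $a_i>0$, $m_i\ge1$ and $\theta>1$. We also show that for sublinear coupling these solutions cannot exist when $\beta>0$.

For a single equation no regularity of the potential is needed, and the method proves the Wei--Yan conjecture for all $N\ge2$, $m\ge1$ and $\theta>0$. The main tool is a linking, modulo $2$, between two families of functions with $2^j$ peaks.

\section{Introduction}

\subsection{Backgrounds and problems}

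Standing waves in two-component models of nonlinear optics and Bose--Einstein condensation lead to the system
\begin{equation}\label{sys}
\left\{\begin{aligned}
-\Delta u+K_1(x)u&=\mu u^{p-1}+\beta\partial_1G(u,v),&&x\in\R^N,\\
-\Delta v+K_2(x)v&=\nu v^{p-1}+\beta\partial_2G(u,v),&&x\in\R^N.
\end{aligned}\right.
\end{equation}
Here $N\ge2$, $\mu,\nu>0$ and $2<p<2^*$, where $2^*=2N/(N-2)$ if $N\ge3$ and $2^*=\infty$ if $N=2$. The coupling is repulsive for $\beta<0$ and attractive for $\beta>0$. The model is $G=u^{\sigma_1+1}v^{\sigma_2+1}$. It is called sublinear if $\sigma_1,\sigma_2\in(0,1)$, and then the energy is not twice differentiable.

For the single equation
\begin{equation}\label{sc}
-\Delta u+K(x)u=\mu u^{p-1},\qquad u\in H^1(\R^N),
\end{equation}
Wei and Yan \cite{WY} constructed infinitely many positive solutions when $K$ is radial and
\begin{equation}\label{WY}
K(x)=1+\frac a{|x|^m}+O\Big(\frac1{|x|^{m+\theta}}\Big),\qquad a>0,\quad m>1,\quad\theta>0 .
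\end{equation}
They conjectured that the symmetry is unnecessary. We use the formulation in \cite{DWY}, which assumes \eqref{WY}. Non-symmetric potentials close to a constant are treated in \cite{CPS,AW}, and planar ones in \cite{DS,DWY}. Del Pino, Wei and Yao \cite{DWY} need
\[
m\min\{1,(p-2)/2\}>2\quad\text{and}\quad\theta>2 .
\]
Under the same restrictions, He, Liu, Wang and Wu \cite{HLWW} recently reached all dimensions. Molle and Passaseo announced in \cite{MP1} a result for all potentials that approach their limit from above more slowly than every exponential. The complete proof in \cite{MP2} assumes in addition that the oscillation of $K$ on $|x|=r$ is exponentially small in $r$, which \eqref{WY} does not imply.

For the cubic system with radial potentials, Peng and Wang \cite{PW} found synchronized solutions, whose components peak at the same points, and segregated solutions, whose components peak at different points. Guo and Zhang \cite{GZ} obtained segregated solutions in the sublinear range by combining a reduction with a minimization in the region where the solution is small. They assume that $\beta<0$ and that $K_1,K_2$ are radial and satisfy \eqref{WY} with the same $m$. They also showed that their solutions have dead cores. See \cite{GGZ,GZ2} for critical exponents and \cite{TVY} for dead cores under strong competition.

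Without symmetry, the cubic system is treated in \cite{AWY} in the plane for small coupling, and synchronized solutions are constructed in \cite{HLWW} for $N=2,3$, $m>2$, $\theta>2$. These works invert the linearization of the reduced problem at a regular polygon. Our aim is to remove the symmetry from the theorem of Guo and Zhang, and we do so by a topological argument that needs no such inversion.

\subsection{Main results}

We write $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for the product and the norm of $H^1(\R^N)$. Let $U$ and $V$ be the positive radial solutions in $H^1$ of $-\Delta w+w=\mu w^{p-1}$ and $-\Delta w+w=\nu w^{p-1}$. For a finite set $X$ put $U_X=\sum_{x\in X}U(\cdot-x)$, and define $V_X$ in the same way.

A sequence $(u_n,v_n)$ of bounded nonnegative solutions of \eqref{sys} is called \emph{segregated} if
\[
\|u_n-U_{X_n}\|+\|v_n-V_{Y_n}\|\to0
\]
for disjoint finite sets $X_n,Y_n$ with $\#X_n,\#Y_n\to\infty$, and the points of $X_n\cup Y_n$ and their mutual distances tend to infinity uniformly. Such solutions are non-radial for large $n$. Our assumptions are the following.
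\begin{itemize}
\item[(G)] $G\in C^1([0,\infty)^2)$, $G(0,0)=0$, and there is $\sigma>0$ such that, for every $R$ and $i=1,2$,
$0\le\partial_iG(s,t)\le C_R\min\{s,t\}^\sigma$ on $[0,R]^2$.
\item[(K1)] $K\in L^\infty(\R^N)$ and $\inf K>0$. As $|x|\to\infty$, we have $K-1=o(|x|^{-1}\ln|x|)$ and $(K-1)e^{\eta|x|}\to+\infty$ for every $\eta>0$.
\item[(K2)] $K=1+W+h$, where $W\in C^1(\R^N)$ is positive, $h=o(W/|x|)$ at infinity, and there are $m_0,M>0$ such that $x\cdot\nabla W\le-m_0W$ and $|x||\nabla W|\le MW$ for large $|x|$.
\end{itemize}

\begin{thm}\label{thm1}
Assume {\rm(G)} and $\beta\le0$, and let $K_1,K_2$ satisfy {\rm(K1)}. Suppose that either
\begin{itemize}
\item[(a)] $K_1$ and $K_2$ satisfy {\rm(K2)}, or
\item[(b)] $K_1$ and $K_2$ are radial and $K_i=1+(a_i+o(1))|x|^{-m}$ with $a_i>0$, $m\ge1$.
\end{itemize}
Then \eqref{sys} has a segregated sequence of solutions whose energy tends to infinity.
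\end{thm}

\begin{remark}\rm
Part (a) is the main result. It applies to bounded potentials with positive infimum such that
\[
K_i=1+a_i(x/|x|)\,|x|^{-m_i}+O(|x|^{-m_i-\theta}),\qquad 0<a_i\in C^1(S^{N-1}),\quad m_i\ge1,\quad\theta>1 .
\]
Thus the leading terms may be anisotropic and of different orders. Any $\theta>0$ is allowed if the remainder is $C^1$ with gradient $O(|x|^{-m_i-1-\theta})$. Condition (G) holds for the model coupling with any $\sigma_1,\sigma_2>0$. It also follows from (G1)--(G3) of \cite{GZ}, by integrating the bound on $\partial_{12}G$. So part (b) contains the main theorem of \cite{GZ}.
\end{remark}

For one equation, (K2) can be dropped.

\begin{thm}\label{thm2}
If $K$ satisfies {\rm(K1)}, then \eqref{sc} has infinitely many positive solutions. In particular, the Wei--Yan conjecture holds for every $N\ge2$, $2<p<2^*$, $m\ge1$ and $\theta>0$.
\end{thm}

In \cite{GZ} the sign of $\beta$ appears as a technical requirement. It is in fact necessary when the coupling is truly sublinear, in the following sense, which is implied by (G4) of \cite{GZ}.
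\begin{itemize}
\item[(G$'$)] There is $\sigma'\in(0,1)$ such that $\liminf_{t\to0^+}t^{-\sigma'}\partial_2G(s,t)>0$, uniformly for $s$ in compact subsets of $(0,\infty)$.
\end{itemize}

\begin{thm}\label{thm3}
Assume {\rm(G)} and {\rm(G$'$)}, and let $K_1,K_2$ satisfy {\rm(K1)}.
\begin{itemize}
\item[(i)] If $\beta>0$, then \eqref{sys} has no segregated sequence of solutions.
\item[(ii)] If $\beta<0$, then for every segregated sequence and every $R>0$ we have $v_n=0$ in $\bigcup_{x\in X_n}B_R(x)$ for large $n$.
\end{itemize}
\end{thm}

\begin{remark}\rm
We do not know whether Theorem \ref{thm1} holds for non-radial potentials that satisfy only \eqref{WY} with $\theta\le1$. Theorems \ref{thm1} and \ref{thm2} do not cover $0<m<1$. Theorem \ref{thm2} does not assert that the energies are unbounded, although under (K2) this follows from Theorem \ref{thm1}.
\end{remark}

The idea of the proof is as follows. Let $c_0$ be the energy of one peak. Any $k$ peaks on a circle have energy at most $kc_0+o(1)$, since crowding lowers the energy. On the other hand, $k=2^j$ peaks on a large system of epicycles have energy above $kc_0$. The two families meet exactly once, and this gives a minimax level slightly above $kc_0$. For the system, a Pohozaev identity keeps the peaks far from the origin, so the two components can be placed at very different scales. A \L ojasiewicz inequality then prevents them from exchanging energy.

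Several ingredients come from earlier work. Cycles made of sums of peaks go back to Bahri and Coron \cite{BC}; see also \cite{BL}. The epicycle manifold was used by Hung, see \cite[Section 2]{BCCLZ}. Forcing $2^j$ points into one fibre of a map is the mechanism of Gromov's waist theorem \cite{Gr} and of the equipartition theorems in \cite{KHA}. Our truncation is in the spirit of \cite{DF}, and our use of small multipliers resembles Struwe's monotonicity trick \cite{St}.

\subsection{Organization}

Section 2 contains estimates for sums of peaks, uniform in their number, and the modification of the coupling. Section 3 constructs the linking. Section 4 proves the a priori estimates that rely on (K2). The theorems are proved in Section 5, and the \L ojasiewicz inequality in the Appendix.

\section{Preliminaries}

In Sections 2--4, except in Section \ref{mod}, we consider one potential $K$ satisfying (K1). Put $f(s)=\mu s_+^{p-1}$, $F(s)=\mu s_+^p/p$ and
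\[
I(u)=\int\tfrac12\big(|\nabla u|^2+Ku^2\big)-F(u),\qquad c_0=\tfrac12\|U\|^2-\int F(U).
\]
We use the following known facts (see \cite{Kw} and \cite[Lemma 3.1]{DWY}). For $K\equiv1$, every nontrivial critical point of $I$ is a translate of $U$. The function $|x|^{(N-1)/2}e^{|x|}U(x)$ has a positive limit at infinity, and $|\nabla^jU|\le C_jU$. Finally, $U$ has Morse index one and is nondegenerate, so that
\begin{equation}\label{nd}
\|w\|^2-\int f'(U)w^2\ge c\|w\|^2-C\langle w,U\rangle^2-C|\langle w,\nabla U\rangle|^2 .
\end{equation}

\subsection{Basic estimates}

For $X=\{x_1,\dots,x_k\}$ let $U_i=U(\cdot-x_i)$ and
\[
P=P(X)=\int|K-1|U_X^2,\qquad Q=Q(X)=\sum_{i\ne j}\langle U_i,U_j\rangle=\sum_{i\ne j}\int f(U_i)U_j .
\]
For $k\ge0$ define
\[
E_k(u)=I(u)-kc_0,\qquad \rho_k(u)=\inf_{\#X=k}\big(\|u-U_X\|+\sqrt{P(X)+Q(X)}\,\big).
\]
The function $\rho_k$ is $1$-Lipschitz. Unless stated otherwise, constants are independent of $k$, and $o(1)$ tends to zero uniformly in $k$ as $P+Q\to0$ or $\rho_k(u)\to0$.

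We have $P\ge c\sum_ie^{-|x_i|/2}$ by (K1), and $cU(x_i-x_j)\le\langle U_i,U_j\rangle\le Ce^{-|x_i-x_j|}$. Hence $D=\min\{|x_i|,|x_i-x_j|:i\ne j\}$ is large when $P+Q$ is small. In that case $\sum_iU_i^\vartheta\le C_\vartheta$ for every $\vartheta>0$.

\begin{lem}\label{inter}
Let $\cE=f(U_X)-\sum_if(U_i)$ and $\widetilde Q=\sum_{i\ne j}\int U_iU_j$. Let $|\psi|\le C(1+|x|)U$ and $\psi_i=\psi(\cdot-x_i)$. Then
\begin{gather}
\int\cE^2+\int\Big(\sum_i|f'(U_X)-f'(U_i)||\psi_i|\Big)^2=o(Q),\quad
\int\Big(F(U_X)-\sum_iF(U_i)\Big)=Q+o(Q),\label{i1}\\
Q+\int|\cE|\sum_i|\psi_i|=o(\widetilde Q),\label{i2}\\
\int_{B_R}U_X^2\le C_RP^2,\qquad\int(K-1)U_X^2=P+o(P),\qquad\int(K-1)^2U_X^2=o(P).\label{i3}
\end{gather}
\end{lem}

\begin{proof}
At a given point, label the peaks so that $U_1\ge U_2\ge\cdots$, and let $T=U_X-U_1$. For every $\vartheta>0$,
\[
U_X+\sum_i|\psi_i|\le CU_1^{1-\vartheta},\qquad T+\sum_{i\ge2}|\psi_i|\le CU_2^{1-\vartheta}.
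\]
The mean value theorem gives $|\cE|+U_1|f'(U_X)-f'(U_1)|\le CU_X^{p-2}T$ and
\[
\Big|F(U_X)-\sum_iF(U_i)-\sum_{i\ne j}f(U_i)U_j\Big|\le C\big(U_X^{p-2}T^2+U_2^{p-2}TU_X\big).
\]
Note that $U_1^aU_2^b\le C(U_1U_2)^{\min\{b,(a+b)/2\}}$ for $a,b>0$. Since $p>2$, the last display and the first two integrands in \eqref{i1} are therefore at most $C(U_1U_2)^{1+\kappa}$ for some $\kappa\in(0,p-2)$. Now \eqref{i1} follows from
\[
\sum_{i\ne j}\int(U_iU_j)^{1+\kappa}\le C\sum_{i\ne j}e^{-(1+\kappa/2)|x_i-x_j|}=o(Q).
\]
In the same way, the left side of \eqref{i2} is at most $C\sum_{i\ne j}\int U_i^{1+\kappa}U_j$. For every $R$,
\[
\int U_i^{1+\kappa}U_j\le\Big(\sup_{|x|\ge R}U^\kappa\Big)\int U_iU_j+C_RU(x_i-x_j).
\]
Moreover $\int U_iU_j/U(x_i-x_j)\to\infty$ as $|x_i-x_j|\to\infty$, by Fatou's lemma, because $\int Ue^{x\cdot e}=\infty$ for $|e|=1$. This proves \eqref{i2}. Finally, $U_X\le C_R\sum_ie^{-|x_i|}\le C_RP$ on $B_R$, and $K-1$ is positive and small outside a large ball. This gives \eqref{i3}.
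\end{proof}

\begin{lem}\label{coord}
There is $\delta_0>0$, independent of $k$, such that every $u\in\cT_k:=\{\rho_k<\delta_0\}$ can be written as
\[
u=U_X+z+w,\qquad z=\sum_i(t_i-1)U_i,\qquad\langle w,U_i\rangle=0,\quad\langle w,\nabla U_i\rangle=0,
\]
with $\sqrt{P+Q}+|t-1|+\|w\|\le C\rho_k(u)$. Up to relabelling, the decomposition is unique among those with $\sqrt{P+Q}+|t-1|+\|w\|\le C\delta_0$, and it is continuous in $u$. Moreover $\|z\|$ is comparable to $|t-1|$, $I''(U_X)[w,w]$ is comparable to $\|w\|^2$, and
\begin{gather}
E_k(u)=\tfrac12(P-Q)-\tfrac{p-2}2\|z\|^2+\tfrac12I''(U_X)[w,w]+o(\rho_k(u)^2),\label{en}\\
\|z\|+\|w\|\le C\|I'(u)\|+o(\sqrt{P+Q}).\label{gr}
\end{gather}
\end{lem}

We call the points of $X$ the peaks of $u$. We decrease $\delta_0$ whenever this is needed to absorb an $o(\cdot)$ term.

\begin{proof}
Let $\|u-U_{X'}\|+\sqrt{P(X')+Q(X')}<\delta_0$. The orthogonality conditions are $k(N+1)$ equations for $(X-X',t-1)$. On a small fixed cube around $0$, their Jacobian differs from an invertible block-diagonal matrix with identical blocks by a matrix with small row and column sums. The simplified Newton map is thus a contraction in both the maximum and the Euclidean norm. So the cube contains exactly one solution. It is continuous in $u$, and
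\begin{equation}\label{move}
|X-X'|+|t-1|\le C\|u-U_{X'}\|.
\end{equation}
Moving each point by at most $1$ changes $P$ and $Q$ by bounded factors. The Schur test gives $\|U_X-U_{X'}\|\le C|X-X'|$ and the claim on $\|z\|$. Any other decomposition with small data lies in the cube after relabelling, because $\langle u,U(\cdot-y)\rangle$ is close to $\|U\|^2$ only when $y$ is close to a point of $X'$.

Choose $\eta_0^2+\sum_{i\ge1}\eta_i^2=1$ with $|\nabla\eta_i|\le C/D$, where for $i\ge1$ the function $\eta_i$ equals $1$ on $B_{D/4}(x_i)$ and vanishes outside $B_{D/2}(x_i)$. Then
\[
I''(U_X)[w,w]=\sum_{i\ge0}I''(U_X)[\eta_iw,\eta_iw]+o(\|w\|^2).
\]
The term $i=0$ is at least $c\|\eta_0w\|^2$, since $\inf K>0$. For $i\ge1$ we have $K-f'(U_X)=1-f'(U_i)+o(1)$ on the support of $\eta_i$, and we apply \eqref{nd}. By orthogonality and the Cauchy--Schwarz inequality, the negative terms add up to $o(\|w\|^2)$. Hence $I''(U_X)[w,w]\ge c\|w\|^2$.

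Next, $I''(U_X)U_i=-(p-2)\langle U_i,\cdot\rangle+b_i$, where $b_i=(K-1+f'(U_i)-f'(U_X))U_i$. Since $\sum_i|b_i|\le C$ and $\int|b_i|=o(1)$, we get $I''(U_X)z=-(p-2)\langle z,\cdot\rangle+o(\|z\|)$. By Lemma \ref{inter},
\[
E_k(U_X)=\tfrac12(P-Q)+o(P+Q),\qquad\|I'(U_X)\|=\|(K-1)U_X-\cE\|_{H^{-1}}=o(\sqrt{P+Q}).
\]
As $U_X$ is uniformly bounded, $\|I''(U_X+\varphi)-I''(U_X)\|\to0$ uniformly as $\|\varphi\|\to0$. Taylor's formula gives \eqref{en}, and testing $I'(u)$ with $w-z$ gives \eqref{gr}.
\end{proof}

\begin{lem}\label{decay}
There are $\Lambda,\alpha>0$ such that every $u\in\cT_k$ with $u\ge0$ and $-\Delta u+Ku\le f(u)$ satisfies $u\le\Lambda e^{-\alpha\dist(x,X)}$. If $k=0$, then $u=0$.
\end{lem}

\begin{proof}
The $H^1$ norms of $u$ on unit balls are uniformly bounded and $p<2^*$, so the local estimate for subsolutions gives $\sup_{B_1(y)}u\le C\|u\|_{L^2(B_2(y))}$. Hence $u\le C$, and $f(u)\le\frac12Ku$ at distance at least some fixed $R_0$ from $X$. In that region compare $u$ with $C\sum_ie^{-2\alpha|x-x_i|}$, where $8\alpha^2=\inf K$. This sum is at most $Ce^{-\alpha\dist(x,X)}$.
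\end{proof}

\subsection{Compactness and deformation}

\begin{lem}\label{split}
If $u_n\rightharpoonup u$ in $H^1$ and $I'(u_n)$ converges in $H^{-1}$, then its limit is $I'(u)$. Along a subsequence, $I(u_n)\to I(u)+lc_0$ for an integer $l\ge0$.
\end{lem}

\begin{proof}
By the Brezis--Lieb lemma, $u_n-u$ is a Palais--Smale sequence for the functional with $K\equiv1$, with energy $I(u_n)-I(u)+o(1)$. By the splitting theorem \cite{BeC,BL}, the level of such a sequence is a finite sum of energies of nontrivial critical points. Each of these equals $c_0$.
\end{proof}

Let $J$ be a $C^1$ function on a Hilbert space, and let $\Pi_1,\dots,\Pi_r$ be locally Lipschitz, with Clarke gradients $\partial\Pi_i$. We call a sequence $z_n$ \emph{almost critical} if $J'(z_n)+\sum_i\zeta_{i,n}\to0$ for some $\zeta_{i,n}\in[0,1]\,\partial\Pi_i(z_n)$.

\begin{lem}\label{def}
Suppose that a closed set $\cA\subset\{J>a\}$ contains no almost critical sequence. Then there is a global flow that fixes $\{J\le a\}$, along which $J$ and all $J+\Pi_i$ are nonincreasing, and along which $J$ decreases at a fixed positive rate in $\cA$. In particular, each $\Pi_i$ increases by at most the decrease of $J$.
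\end{lem}

\begin{proof}
We argue as in \cite{Ch}. For $z\in\cA$ the convex set $J'(z)+\sum_i[0,1]\partial\Pi_i(z)$ has distance at least some fixed $2c>0$ from $0$. So there is a unit vector along which $J$ and all $J+\Pi_i$ have generalized directional derivatives less than $-c$. By upper semicontinuity this persists in a neighbourhood of $z$ contained in $\{J>a\}$. Glue these vectors, and the zero field on the complement of $\cA$, by a locally Lipschitz partition of unity.
\end{proof}

\subsection{Modifications}\label{mod}

Assume (G) and $\beta\le0$. Fix $\chi:\R\to[0,2]$ with $\chi(s)=s_+$ for $s\le1$, $\chi\in C^1(0,\infty)$ and $0\le\chi'\le1$. Let $\bar u,\bar v$ be positive, bounded and continuous, and let $\min\{\bar u,\bar v\}$ decay exponentially. Set
\[
\widetilde G(x,s,t)=G\big(\bar u\chi(s/\bar u),\bar v\chi(t/\bar v)\big),\qquad\cG(u,v)=|\beta|\int\widetilde G(x,u,v).
\]
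By (G), $\widetilde G$ is $C^1$ in $(s,t)$ and
\begin{equation}\label{Gb}
0\le\widetilde G,\ \partial_s\widetilde G,\ \partial_t\widetilde G\le C\min\{\bar u,\bar v,s_+,t_+\}^\sigma,
\end{equation}
where $C$ depends on $\sup(\bar u+\bar v)$. Let $I_1,I_2$ be the functionals for $(K_1,\mu)$ and $(K_2,\nu)$. Then $J=I_1(u)+I_2(v)+\cG(u,v)$ is of class $C^1$. Testing with the negative parts shows that a critical point of $J$ is nonnegative. Its components are subsolutions of the uncoupled equations, and it solves \eqref{sys} if $u\le\bar u$ and $v\le\bar v$.

\section{A linking in the space of peaks}

Let $k=2^j$ be large. Homology has coefficients in $\mathbb Z_2$. Let $\cB$ be the $k(N+1)$-dimensional manifold of unordered collections $(X,t)=\{(x_i,t_i)\}$ with distinct $x_i\in\R^N$ and $t_i\in\R$. Put $\iota(X,t)=\sum_it_iU_i$. Lemma \ref{coord} defines a continuous map $\pi:\cT_k\to\cB$, $u\mapsto(X,t)$.

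Write $x=(x',x'')\in\R^2\times\R^{N-2}$. Let $\cC\subset\cB$ consist of the collections whose points $x_i$ lie on a common circle $\{|x'|=r,\ x''=\text{const}\}$. It is a submanifold of dimension $d=2k+N-1$ and a closed subset of $\cB$.

\subsection{Circles and epicycles}

\begin{lem}\label{epi}
There is a compact submanifold $Z\subset\cB$ without boundary, of codimension $d$, that meets $\cC$ at exactly one point and does so transversally. On $Z$ we have $t_i=1$, $k/2\le|x_i|\le2k^2$, and $|x_i-x_{i'}|\ge1/2$ for $i\neq i'$.
\end{lem}

\begin{proof}
Let $\cM_0$ consist of the single set $\{0\}$, and let $\cM_{i+1}$ consist of the sets
\[
(Y+3^ie)\cup(Y'-3^ie),\qquad Y,Y'\in\cM_i,\quad e\in S^{N-1}.
\]
By induction, a member of $\cM_i$ has $2^i$ points at mutual distances at least $2$, has barycentre $0$, and lies in the closed ball of radius $(3^i-1)/2$. The distance between the two halves exceeds their diameters. So a set determines its halves, and their barycentres determine $\pm e$. Thus $\cM_j$ is a compact submanifold, of dimension $(k-1)(N-1)$, of the space of $k$-point sets.

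If a member of $\cM_j$ lies on a line parallel to the first axis, then taking barycentres shows that all its $k-1$ vectors $e$ are parallel to that axis. There is exactly one such member. Suppose that a tangent vector at this member gives all points the same velocity orthogonally to the axis. Taking barycentres again, every $e$ has velocity zero, so the tangent vector vanishes.

Put $R=3^j\in[k,k^2]$ and
\[
\Psi(y)=\big((R+y_2)\cos(y_1/R),\ (R+y_2)\sin(y_1/R),\ y''\big),\qquad|y|<R/2 .
\]
This is a diffeomorphism onto its image, with $|\Psi(y)-\Psi(\tilde y)|\ge|y-\tilde y|/4$ and $R/2\le|\Psi|\le2R$. Two images lie on the same circle exactly when the two points lie on a line parallel to the first axis. Take $Z=\Psi(\cM_j)$, with all $t_i=1$. Since $(k-1)(N-1)+d=k(N+1)$, the lemma follows.
\end{proof}

Let $Z_s$ be obtained from $Z$ by the dilation $x_i\mapsto sx_i$. It also meets $\cC$ once and transversally.

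\subsection{Energy levels}

Suppose that $X$ lies on a circle of radius $r$ and $Q\le1$. At least half of the arcs between consecutive points have length at most $4\pi r/k$. Hence $Q\ge cke^{-8\pi r/k}$, and $r\ge c_1k\ln k$. Since $U_X^2\le CU_X$, every $X$ with $Q\le1$ and all $|x_i|\ge c_1k\ln k$ satisfies
\[
P\le\eps_k:=Ck\sup_{|y|\ge c_1k\ln k}\int|K-1|\,U(\cdot-y).
\]
By (K1), $\eps_k\to0$. Define
\[
\Gamma=\{(X,t)\in\cC:P+Q+|t-1|^2<\eps_k^{2/3}\}.
\]
On $\Gamma$ we have $\pi\circ\iota=\mathrm{id}$, and \eqref{en} gives
\begin{equation}\label{up}
E_k\circ\iota\le P-c(Q+|t-1|^2)\le\eps_k .
\end{equation}
All points of a circle have the same modulus, and $P\to0$ as this modulus tends to infinity. By \eqref{up}, the set $\Gamma_a=\{\xi\in\Gamma:E_k(\iota\xi)\ge a\}$ is therefore compact for every $a>0$.

On $Z_s$ we have $Q\le Ck^2e^{-s/2}$, while by (K1) $P$ decays more slowly than every exponential in $s$. So there is $s_0=s_0(k)$ such that $8Q\le P\le\eps_k$ on $Z_s$ for all $s\ge s_0$. By \eqref{en},
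\begin{equation}\label{low}
E_k\ge\tfrac14P+c\|w\|^2\quad\text{on }\pi^{-1}(Z_s),\quad s\ge s_0 .
\end{equation}
Put $b_k=\frac18\min_{Z_{s_0}}P\in(0,\eps_k/8]$. Under (K2) we have $W\ge c(1+|x|)^{-M}$, so we may take $s_0=k$, and then
\begin{equation}\label{bk}
b_k\ge ck^{-3M}.
\end{equation}
For a set $\cN\subset H^1$ we write $\cN^a=\{u\in\cN:E_k(u)<a\}$.

\begin{pro}\label{class}
The fundamental class $[\Gamma]\in H_d(\Gamma,\Gamma\setminus\Gamma_{b_k})$ has nonzero image under $\iota$ in $H_d(\cT_k,\cT_k^{2b_k})$.
\end{pro}

\begin{proof}
By \eqref{low}, $\pi$ maps $\cT_k^{2b_k}$ into $\cB\setminus Z_{s_0}$. Pull back by $\pi$ the Thom class of $Z_{s_0}$ in $H^d(\cB,\cB\setminus Z_{s_0})$. Its value on $\iota_*[\Gamma]$ is the intersection number of $\Gamma$ and $Z_{s_0}$, which is $1$.
\end{proof}

\begin{pro}\label{PS}
$E_k$ has a Palais--Smale sequence at a level in $[b_k,\eps_k]$.
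\end{pro}

\begin{proof}
Suppose not. Apply Lemma \ref{def} with $r=0$, $a=b_k/2$ and $\cA=\{b_k\le E_k\le\eps_k\}$. We obtain a continuous map $\Phi:\Gamma\to H^1$ with $E_k\circ\Phi<b_k$ and $\Phi=\iota$ outside the compact set $\Gamma_a$. Consider $\pi\circ\Phi$ on the open set $\Phi^{-1}(\cT_k)$.

If $\pi\Phi(\xi)\in Z_s$ with $s\ge s_0$, then $c\|w\|^2\le b_k$ by \eqref{low}, so $\rho_k(\Phi(\xi))\le\delta_0/2$. Hence the preimage of $\bigcup_{s_0\le s\le S}Z_s$ is closed in $\Gamma$ for each $S$. It lies in the union of $\Gamma_a$ and the arc $\{Z_s\cap\cC:s_0\le s\le S\}$, so it is compact. The intersection number modulo $2$ of $\pi\circ\Phi$ with $Z_s$ is therefore defined and independent of $s\ge s_0$.

For $s=s_0$ this number is $0$, by \eqref{low}. On the compact set $\Phi(\Gamma_a)$ we have $\langle u,U(\cdot-y)\rangle\to0$ uniformly as $|y|\to\infty$. So for large $s$ this set misses $\pi^{-1}(Z_s)$, and the point $Z_s\cap\cC$ lies in $\Gamma\setminus\Gamma_a$. The intersection number is then $1$, a contradiction.
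\end{proof}

\section{A priori estimates and penalization}

In this section $K$ also satisfies (K2), and $\Theta(u)=\int Wu^2$. We have $|K-1|\le CW$ everywhere, $W\le2(K-1)$ outside a ball, and $W(x)\le CW(y)(1+|x-y|)^M$. For $u\in\cT_k$ write $\varphi=u-U_X$. By \eqref{i3} and $|\nabla U_X|\le CU_X$,
\begin{equation}\label{Th}
\sum_iW(x_i)\le CP,\qquad P\le C(\Theta(u)+\|\varphi\|^2),\qquad\int W(u^2+|\nabla u|^2)\le C(P+\|\varphi\|^2).
\end{equation}

\subsection{Estimates for solutions}

\begin{lem}\label{poh}
Let $u\in\cT_k$ solve $I'(u)+\lambda\Theta'(u)=g$, where $0\le\lambda\le1$, $|g|\le\omega e^{-\sqrt{|x|}}$ and $\omega\le1$. Then $\Theta(u)\le C(E_k(u)+C\omega)$.
\end{lem}

\begin{proof}
Estimate \eqref{gr} holds for the potential $K+2\lambda W$, uniformly in $\lambda$. Thus
\begin{equation}\label{ph}
\|\varphi\|^2\le C\omega+o(P+Q).
\end{equation}
Write the equation as $-\Delta u+u=f(u)+q$, with $q=g-((1+2\lambda)W+h)u$. Put $a=N-(N-2)p/2$ and $\cD u=x\cdot\nabla u+\frac{N-2}2u$. The Pohozaev and Nehari identities give
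\[
H(u):=\int\big(u^2-aF(u)\big)=-\int q\,\cD u .
\]
We integrate the term containing $W$ by parts and use $(1+|x|)(|\nabla W|+|h|)\le CW$. By \eqref{Th},
\begin{equation}\label{H}
|H(u)|\le C(P+\|\varphi\|^2+\omega).
\end{equation}

On the other hand $H(U)=0$, so \eqref{i1} gives
\[
H(u)=\widetilde Q+O(Q)+\int\big(2U_X-af(U_X)\big)\varphi+O(\|\varphi\|^2).
\]
Let $\psi=\cD U$ and $\cL_i=-\Delta+1-f'(U_i)$. A direct computation shows that $\cL_i\psi_i=af(U_i)-2U_i$. Hence the last integral equals $-\sum_i\int\psi_i\cL_i\varphi-a\int\cE\varphi$. By the equation,
\[
\cL_i\varphi=\mathcal R+\big(f'(U_X)-f'(U_i)\big)\varphi+\cE+q,\qquad\mathcal R=f(u)-f(U_X)-f'(U_X)\varphi .
\]
We claim that $|\mathcal R|\sum_i|\psi_i|\le C(\varphi^2+|\varphi|^p)$. This is clear for $p\ge3$. For $p<3$ it follows from $|\mathcal R|\le CU_X^{p-3}\varphi^2$ and $\sum_i|\psi_i|U_i^{p-3}\le C$. Also, by \eqref{Th},
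\[
\int|q|\sum_i|\psi_i|\le C\Big(\omega+\Theta(u)+\sum_iW(x_i)\Big)\le C(P+\|\varphi\|^2+\omega).
\]
The remaining terms are controlled by \eqref{i1} and \eqref{i2}. Together with \eqref{H} we obtain $\widetilde Q\le C(P+\|\varphi\|^2+\omega)+o(\widetilde Q)$. Since $Q=o(\widetilde Q)$, \eqref{ph} yields $Q=o(P+\omega)$. Now \eqref{en} gives $E_k(u)\ge\frac14P-C\omega$, and we conclude by \eqref{Th}.
\end{proof}

The next lemma is proved in the Appendix.

\begin{lem}\label{loj}
If $I'(u_*)=0$, then $|I(u)-I(u_*)|\le C\|I'(u)\|$ for $u$ in an $H^1$ neighbourhood of $u_*$, with $C$ depending on $u_*$.
\end{lem}

For fixed $k$, let $\cK(\omega)$ be the set of $u\ge0$ such that $\rho_l(u)\le\delta_0/2$ for some $l\le k$ and $-\omega e^{-\sqrt{|x|}}\le I'(u)\le0$.

\begin{lem}\label{wall}
{\rm(i)} The peaks of all $u\in\cK(1)$ lie in a ball $B_{R_k}$, and $u\le\Lambda_ke^{-\alpha|x|}$.

{\rm(ii)} There is a finite set $\cV\subset\R$ such that $\dist(E_l(u),\cV)\le C_k\omega$ for all $l\le k$, all sufficiently small $\omega\ge0$ and all $u\in\cK(\omega)$.
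\end{lem}

\begin{proof}
(i) Let $y$ be a peak of maximal modulus $r$, and suppose that $r$ is large. One of the $k$ shells
\[
(3i-1)\sqrt r\le|x-y|<(3i+2)\sqrt r,\qquad1\le i\le k,
\]
contains no peak. Take a cutoff function $\eta$ that equals $1$ on $B_{3i\sqrt r}(y)$ and vanishes outside $B_{(3i+1)\sqrt r}(y)$. By Lemma \ref{decay} and the Caccioppoli inequality, the $H^1$ norm of $u$ on the support of $\nabla\eta$ is $O(e^{-c\sqrt r})$. Testing the equation with $\eta\,\partial_eu$, where $e=y/r$, we find
\[
-\tfrac12\int\eta\,\partial_eW\,u^2+\int\eta\,hu\,\partial_eu=O(e^{-c\sqrt r}).
\]
On the support of $\eta$, (K2) gives $\partial_eW\le-m_0W(y)/(2r)$ and $h=o(W(y)/r)$ as $r\to\infty$. Since $\int\eta u^2\ge c$ and $\|u\|\le C_k$, we get $W(y)/r\le C_ke^{-c\sqrt r}$. As $W(y)\ge cr^{-M}$, this bounds $r$. The decay follows from Lemma \ref{decay}.

(ii) By (i) and elliptic estimates, $\cK(1)$ is compact in $H^1$. Hence $\cK(\omega)$ lies in any given neighbourhood of $\cK(0)$ when $\omega$ is small. Cover $\cK(0)$ by finitely many neighbourhoods as in Lemma \ref{loj}, and let $\cV$ consist of the numbers $E_l(u_*)$, $l\le k$, for their centres $u_*$.
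\end{proof}

\subsection{Penalization}

Given $\tau,\delta>0$, put
\[
\Pi(u)=\big(\Theta(u)-\tau\delta^2\big)_++\tau\delta\big(\rho_k(u)-\delta\big)_+ .
\]
We call $g$ an \emph{$\omega$-forcing} for $u$ if $-\omega e^{-\sqrt{|x|}}\le g\le0$ and $g=0$ where $u\le0$.

\begin{pro}\label{key}
Fix $\tau$ small. For all sufficiently small $\delta$ and all $k$ the following holds. Suppose that
\[
\Pi(u_n)\le\tau\delta^2,\qquad|E_k(u_n)|\le\tau^2\delta^2,\qquad I'(u_n)+\zeta_n-g_n\to0,
\]
where $\zeta_n\in[0,1]\partial\Pi(u_n)$ and $g_n$ is an $\omega$-forcing for $u_n$ with $\omega\le\tau^2\delta^2$. Then, along a subsequence, $\zeta_n=0$, $u_n\rightharpoonup u\ge0$ and $g_n\to I'(u)$ in $H^{-1}$. Moreover, for some $l\le k$,
\[
\rho_l(u)\le\delta\quad\text{and}\quad E_k(u_n)\to E_l(u).
\]
\end{pro}

\begin{proof}
We have $\Theta(u_n)\le2\tau\delta^2$ and $\rho_k(u_n)\le2\delta$. Since $\|\Theta'\|\le C\sqrt\Theta$, it follows that $\|I'(u_n)\|\le C\sqrt\tau\,\delta$ for large $n$. Using \eqref{gr}, \eqref{Th} and \eqref{en} in turn, we find that $\|\varphi_n\|^2$, $P$ and $Q$ are at most $C\tau\delta^2$. So $\rho_k(u_n)<\delta$, and $\zeta_n=\lambda_n\Theta'(u_n)$ with $\lambda_n\in[0,1]$.

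Pass to a subsequence with $u_n\rightharpoonup u$, $\lambda_n\to\lambda$ and $g_n\rightharpoonup g$ in $L^2$. Because of the decaying weights, $g_n\to g$ and $\Theta'(u_n)\to\Theta'(u)$ in $H^{-1}$, and $\Theta(u_n)\to\Theta(u)$. Choose sets $X_n$ with $\|u_n-U_{X_n}\|+\sqrt{P+Q}<\delta$. We may assume that $l$ of their points converge and the others tend to infinity. Lower semicontinuity gives $\rho_l(u)\le\delta$.

By Lemma \ref{split}, $I'(u)+\lambda\Theta'(u)=g$, and $E_k(u_n)-E_l(u)$ tends to an integer multiple of $c_0$. Both terms are $O(\delta^2)$, so this multiple is $0$. Lemma \ref{poh} now gives $\Theta(u)\le C\tau^2\delta^2<\tau\delta^2$. Hence $\zeta_n=0$ for large $n$. Testing with the negative part of $u_n$ shows that $u\ge0$.
\end{proof}

\section{Proof of the main results}

\subsection{Proof of Theorem \ref{thm2}}

Palais--Smale sequences of $I$ are bounded. By Proposition \ref{PS} and Lemma \ref{split}, for each large $k=2^j$ there is a critical point $u_k$ with
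\[
I(u_k)\in c_0\mathbb Z+[b_k,\eps_k].
\]
Since $b_k>0$ and $\eps_k\to0$, the $u_k$ are nonzero for large $k$, and their energies take infinitely many values. They are positive by the maximum principle. \qed

\subsection{Proof of Theorem \ref{thm1}(a)}

From now on the subscript $i=1,2$ indicates the component. Take large powers of two $k_1,k_2$. Let $E_i,\eps_i,b_i,\Gamma_i,\cT_i$ be the objects of Sections 2 and 3 for the $i$th equation with $k=k_i$. Let $\Pi_i$ be the penalization with $\delta_i=\eps_i^{1/4}$. On $\iota(\Gamma_i)$ both $\Theta$ and $\rho_{k_i}^2$ are $O(\eps_i^{2/3})$, so $\Pi_i=0$ there. We fix $k_1$ and take $k_2$ much larger. Constants may depend on $k_1$. The sets $\cK(\omega)$ and $\cV$ refer to the first equation with $k=k_1$.

\medskip\noindent\textbf{Step 1. A level for the first component.} For $\gamma\in[2\eps_1,3\eps_1]$ consider the open sets
\[
\cN_\gamma=\{u:\Pi_1(u)+(E_1(u)-b_1)_+<\gamma\},\qquad\iota(\Gamma_1)\subset\cN_\gamma\subset\cT_1 .
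\]
Let $c(\gamma)$ be the infimum of the $a\ge b_1$ for which $\iota_*[\Gamma_1]$ vanishes in $H_*(\cN_\gamma,\cN_\gamma^a)$. By Proposition \ref{class} and \eqref{up}, $2b_1\le c(\gamma)\le\eps_1$.

We claim that $c=c(\gamma)$ belongs to $\cV$. Otherwise choose $\eta<b_1$ with $[c-\eta,c+\eta]\cap\cV=\emptyset$. By Proposition \ref{key} and Lemma \ref{wall} with $\omega=0$, the set $\{\Pi_1\le3\eps_1,\ |E_1-c|\le\eta\}$ contains no almost critical sequence. The flow of Lemma \ref{def} with $a=b_1$ preserves $\cN_\gamma$ and moves $\cN_\gamma^{c+\eta}$ into $\cN_\gamma^{c-\eta}$. This contradicts the definition of $c$.

Since $\cV$ is finite, there are $\gamma<\gamma'$ with $c(\gamma)=c(\gamma')=:c_*$. They do not depend on $k_2$.

\medskip\noindent\textbf{Step 2. The truncation.} If $\rho_l(v)\le\delta_2$ for some $l$, then by \eqref{Th} the peaks of $v$ lie outside $B_L$, where $L=c\delta_2^{-2/M}$. In Section \ref{mod} take
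\[
\bar u=\Lambda_{k_1}e^{-\alpha|x|},\qquad\bar v=\Lambda e^{-\alpha(L-|x|)_+},
\]
with $\alpha,\Lambda$ valid for both equations. Then $\min\{\bar u,\bar v\}\le Ce^{-\alpha(L+|x|)/3}$. By \eqref{Gb}, $0\le\cG\le\omega$, and $\beta\partial_s\widetilde G$, $\beta\partial_t\widetilde G$ are $\omega$-forcings for $u$, $v$, with
\[
\omega=Ce^{-cL}=o(\delta_2^2)\qquad\text{as }k_2\to\infty .
\]
A function $v\in\iota(\Gamma_2)$ has its peaks outside $B_{2k_2}$, so $\cG(u,v)\le Ce^{-ck_2}$ for every $u$. Put $\eta=b_2/8$. By \eqref{bk}, $\cG(u,v)\le\eta$ for such $v$.

\medskip\noindent\textbf{Step 3. The minimax for the system.} Let $\cJ=E_1(u)+E_2(v)+\cG(u,v)$, which differs from $J$ by a constant. Consider the products of open pairs
\begin{align*}
(A,A_0)&=(\cN_\gamma^{c_*+\eta},\cN_\gamma^{b_1})\times(\Gamma_2,\Gamma_2\setminus(\Gamma_2)_{b_2}),\\
(B,B_0)&=(\cN_{\gamma'},\cN_{\gamma'}^{c_*-\eta})\times(\cT_2,\cT_2^{2b_2}),
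\end{align*}
where $(S,S_0)\times(T,T_0)=(S\times T,\ S_0\times T\cup S\times T_0)$. We identify $\Gamma_2$ with $\iota(\Gamma_2)$. By the exact sequence of a triple, $\iota_*[\Gamma_1]$ comes from $H_*(\cN_\gamma^{c_*+\eta},\cN_\gamma^{b_1})$. It is nonzero in $H_*(\cN_{\gamma'},\cN_{\gamma'}^{c_*-\eta})$ because $c(\gamma')=c_*$. By Proposition \ref{class} and the K\"unneth formula, the inclusion induces a nonzero map
\begin{equation}\label{nz}
H_*(A,A_0)\to H_*(B,B_0).
\end{equation}
For large $k_2$, Step 2 and $\cG\ge0$ give
\[
\cJ\le c_*+2\eps_2\ \text{ on }A,\qquad\cJ\le c_*+10\eta\ \text{ on }A_0,\qquad B\cap\{\cJ<c_*+15\eta\}\subset B_0 .
\]
We claim that
\[
\cA=\{\Pi_1(u)\le3\eps_1,\ \ \Pi_2(v)\le2\eps_2,\ \ c_*+11\eta\le\cJ\le c_*+2\eps_2\}
\]
contains an almost critical sequence for $\cJ,\Pi_1,\Pi_2$. Suppose not, and take the flow of Lemma \ref{def} with $a=c_*+10\eta$. It fixes $A_0$. Along an orbit starting in $A$, the value of $\cJ$ drops by at most $2\eps_2$, so $\Pi_1$ and $\Pi_2$ increase by at most $2\eps_2$. Hence $v$ stays in $\cT_2$, with $|E_2(v)|\le C\delta_2^2$. Consequently $E_1(u)$ increases by at most $C\delta_2^2$, and $u$ stays in $\cN_{\gamma'}$ if $k_2$ is large. So the orbit stays in $B$, and it stays in $\cA$ until $\cJ<c_*+11\eta$. The flow thus carries $A$ into $B_0$ in finite time, which contradicts \eqref{nz}.

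\medskip\noindent\textbf{Step 4. Passage to the limit.} Let $(u_n,v_n)\in\cA$ be almost critical. Since $|E_2(v_n)|\le C\delta_2^2$, we have $|E_1(u_n)-c_*|\le C\delta_2^2$, and Proposition \ref{key} applies to $u_n$. Along a subsequence, $u_n\rightharpoonup u\in\cK(\omega)$. By Lemma \ref{wall}(ii), $\lim E_1(u_n)$ is within $C\omega$ of $\cV$. As $c_*$ is an isolated point of $\cV$, for large $k_2$ we get
\begin{equation}\label{e1}
|\lim E_1(u_n)-c_*|\le C\omega .
\end{equation}
It follows that $|E_2(v_n)|\le2\eps_2+C\omega\le\tau^2\delta_2^2$ for large $n$. So Proposition \ref{key} applies to $v_n$ as well, and $v_n\rightharpoonup v$. By \eqref{Gb} and dominated convergence, $(u,v)$ is a critical point of $J$, and $\rho_{l_1}(u)\le\delta_1$, $\rho_{l_2}(v)\le\delta_2$ for some $l_i\le k_i$. Lemmas \ref{wall} and \ref{decay} give $u\le\bar u$ and $v\le\bar v$. Hence $(u,v)$ solves \eqref{sys}.

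If $l_1=0$, then $u=0$ by Lemma \ref{decay}, so $E_1(u_n)\to0$, contrary to \eqref{e1}. If $l_2=0$, then $v=0$ and $u\in\cK(0)$. In that case $E_2(v_n)\to0$, $\cG(u_n,v_n)\to0$ and $E_1(u_n)\to c_*$, contrary to $\cJ\ge c_*+11\eta$. Thus $l_1,l_2\ge1$.

Finally let $k_1\to\infty$, and each time choose $k_2$ so large that also $L\ge2R_{k_1}$ and $\omega\le1$. Then $\delta_1,\delta_2\to0$, so the peaks and their mutual distances tend to infinity. Lemma \ref{wall}(i), applied to each equation, then forces $l_1,l_2\to\infty$. The sequence is therefore segregated, and by \eqref{en} its energy tends to infinity. \qed

\subsection{Proof of Theorem \ref{thm1}(b)}

Let $r_\ell=\frac m{2\pi}\ell\ln\ell$ and $\eps=\ell r_\ell^{-m}$. Here $o(1)$ refers to $\ell\to\infty$. We work with pairs invariant under $O(N-2)$, acting on $x''$, and under the dihedral group of order $2\ell$, acting on $x'$. For $\xi=(r,\varrho,\vartheta)$ with $0<\vartheta<\pi/\ell$, let $X$ and $Y$ be the orbits of $(r,0,0)$ and $(\varrho\cos\vartheta,\varrho\sin\vartheta,0)$. They have $\ell$ and $2\ell$ points. Put $P=P_1(X)+P_2(Y)$, $Q=Q_1(X)+Q_2(Y)$ and
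\[
\Omega=\{\xi:r\le1.1r_\ell,\ \varrho\le2.2r_\ell,\ Q\le\eps\},\qquad\cS=\{(U_X,V_Y):\xi\in\Omega\}.
\]
By \eqref{move} and uniqueness in Lemma \ref{coord}, an invariant pair within $2\sqrt\eps$ of $\cS$ has peaks of this form, with one amplitude on each orbit. This gives continuous coordinates $(\xi,t_1,t_2)\in\R^5$, for which $Q\le C\eps$. Considering neighbouring peaks, we see that $Q\le C\eps$ forces $r\ge(1-o(1))r_\ell$ and $\varrho\ge(2-o(1))r_\ell$. Moreover
\[
\tfrac12P=\eps\big(A_1(r_\ell/r)^m+A_2(2r_\ell/\varrho)^m+o(1)\big)
\]
with constants $A_i>0$. Let $A=A_1+A_2$. Taking $\vartheta=\pi/(2\ell)$ and letting $r/r_\ell$ and $\varrho/(2r_\ell)$ decrease slowly to $1$, we find an interior point $\xi_*\in\Omega$ with $\frac12P=(A+o(1))\eps$ and $Q=o(\eps)$.

In Section \ref{mod} take $\bar u=\Lambda e^{-\alpha(|x|-1.2r_\ell)_+}$ and $\bar v=\Lambda e^{-\alpha(1.8r_\ell-|x|)_+}$. Then $\cG$ and $\cG'$ are $O(e^{-cr_\ell})$. Define $\cJ$ as before, with $k_1=\ell$ and $k_2=2\ell$. Let $\Gamma$ be the compact set of $(\xi,t_1,t_2)$ with $\xi\in\Omega$ and $\|(t_1-1)U_X\|^2+\|(t_2-1)V_Y\|^2\le\eps$, identified with the pairs $(t_1U_X,t_2V_Y)$. By \eqref{en},
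\[
\cJ\le(A+o(1))\eps\ \text{ on }\Gamma,\qquad\cJ\le(A-c)\eps\ \text{ on }\partial\Gamma,
\]
and $\cJ\ge(A-o(1))\eps$ at every pair with coordinates $(\xi_*,1,1)$. For a small fixed $\tau$ let
\[
\Pi=\tau\sqrt\eps\,\big(\dist(\cdot,\cS)-\sqrt\eps\big)_+,\qquad\cA=\{\Pi\le\tau\eps,\ |\cJ-A\eps|\le\tau^2\eps\}.
\]
Suppose that $\cA$ contains no almost critical sequence. The flow of Lemma \ref{def} with $a=(A-2\tau^2)\eps$ then fixes $\partial\Gamma$, keeps $\Gamma$ in $\{\Pi\le\tau\eps\}$, and moves it below the level $(A-\tau^2)\eps$. The coordinates give a map $\Gamma\to\R^5$ that is the identity on $\partial\Gamma$ and omits $(\xi_*,1,1)$. This is impossible by Brouwer degree theory.

Along an almost critical sequence in $\cA$, \eqref{gr} gives $\|u-U_X\|+\|v-V_Y\|\le C\tau\sqrt\eps$. Then \eqref{en} gives $\frac12(P-Q)\ge(A-C\tau^2)\eps$, which forces $\xi\in\Omega$. So $\Pi$ vanishes near the terms of the sequence, and it is a Palais--Smale sequence. Since $\cS$ is compact, a weak limit lies within $\sqrt\eps$ of $\cS$. It is a critical point of $J$ by symmetric criticality, and it solves \eqref{sys} by Lemma \ref{decay}. Letting $\ell\to\infty$ completes the proof. \qed

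\subsection{Attractive coupling and dead cores}

\begin{proof}[Proof of Theorem \ref{thm3}]
Let $(u_n,v_n)$ be segregated and take any $x_n\in X_n$. After translating $x_n$ to the origin, $u_n\to U$ and $v_n\to0$ in $H^1_{\rm loc}$, and almost everywhere along a subsequence.

(i) If $\beta>0$, then $v_n>0$ by the strong maximum principle. Test the second equation with $\zeta^2/v_n$, where $0\ne\zeta\in C_0^\infty(B_1)$. This gives
\[
\int|\nabla\zeta|^2+\|K_2\|_\infty\int\zeta^2\ge\beta\int\zeta^2\,\frac{\partial_2G(u_n,v_n)}{v_n}.
\]
By (G$'$) and Fatou's lemma the right side tends to infinity, a contradiction.

(ii) If $\beta<0$, both components are subsolutions, so they are uniformly bounded as in Lemma \ref{decay}. By elliptic estimates the convergence is locally uniform. Hence (G$'$) gives $\Delta v_n\ge c_Rv_n^{\sigma'}$ in $B_{R+1}$ for large $n$. We use the usual dead core barrier, as in \cite{GZ,TVY}. For a small $b=b(R)>0$ and every $y\in B_R$, the function $\bar w=b|x-y|^{2/(1-\sigma')}$ satisfies $\Delta\bar w\le c_R\bar w^{\sigma'}$. For large $n$ we have $v_n\le b$ in $B_{R+1}$, so comparison in $B_1(y)$ gives $v_n(y)=0$.
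\end{proof}

\appendix
\section{Proof of Lemma \ref{loj}}

We follow the scheme of Simon \cite{Si}. Since $f$ is not analytic at $0$, we work in a space weighted by $u_*$. The case $u_*=0$ is clear, so let $u_*>0$. Put $A=-\Delta+K$ and $\cL=A-f'(u_*)$, and let $(\cdot,\cdot)$ be the $L^2$ product. Choose $\zeta_1,\dots,\zeta_n\in C_0^\infty$ close to an $L^2$-orthonormal basis of $\ker\cL$. Then
\[
\cF(u)=I'(u)+\sum_i(\zeta_i,u-u_*)\zeta_i
\]
has an invertible derivative at $u_*$, so it is a local $C^1$ diffeomorphism from $H^1$ to $H^{-1}$. For small $\xi\in\R^n$ let $u(\xi)=\cF^{-1}(\sum_i\xi_i\zeta_i)$ and $\phi(\xi)=I(u(\xi))$.

\medskip\noindent\textbf{Step 1. $\phi$ is analytic near $0$.} Let $\cX$ be the Banach space of $w\in H^1$ with $w/u_*\in L^\infty$. The operator $A^{-1}$ preserves positivity and $A^{-1}f(u_*)=u_*$. So it maps $f(u_*)L^\infty$ boundedly into $\cX$. Since
\[
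f(u_*+w)=f(u_*)(1+w/u_*)^{p-1},\qquad F(u_*+w)=F(u_*)(1+w/u_*)^p,
\]
both $A^{-1}\cF:\cX\to\cX$ and $I:\cX\to\R$ are analytic near $u_*$.

The derivative of $A^{-1}\cF$ at $u_*$ is injective. To see that it is onto, take $y\in\cX$ and solve $\cF'(u_*)(y+w)=Ay$ with $w\in H^1$. Then $|\cL w|\le Cf(u_*)$, and $w$ is locally bounded. Fix $0<\kappa<p-2$. The equation for $u_*$ gives
\[
\cL u_*=-(p-2)f(u_*),\qquad\cL(u_*^{1+\kappa})\le-\kappa Ku_*^{1+\kappa}.
\]
Outside a large ball we therefore have $\bar w:=u_*-u_*^{1+\kappa}>0$, $\cL\bar w\ge f(u_*)$ and $K-f'(u_*)\ge c>0$. By the maximum principle $|w|\le C\bar w$ there, so $w\in\cX$. The analytic inverse function theorem now shows that $\xi\mapsto u(\xi)\in\cX$ is analytic, and hence so is $\phi$.

\medskip\noindent\textbf{Step 2. Conclusion.} For $u$ near $u_*$ put $\xi_i=(\zeta_i,u-u_*)$. Then $\cF(u)-\cF(u(\xi))=I'(u)$, so $\|u-u(\xi)\|\le C\|I'(u)\|$. Consequently
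\[
|I(u)-\phi(\xi)|\le C\|I'(u)\|,\qquad|\nabla\phi(\xi)|\le C\|I'(u(\xi))\|\le C\|I'(u)\|.
\]
The \L ojasiewicz inequality for analytic functions \cite{Lo} states that $|\phi(\xi)-\phi(0)|^\vartheta\le C|\nabla\phi(\xi)|$ near $0$, for some $\vartheta\in(0,1)$. The lemma follows. \qed

\end{document}
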